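\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{main}{Theorem}
\newtheorem{cor}[main]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\Lag}{\mathscr{L}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\eps}{\varepsilon}

\title{Hofer's metric is not flat in the large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group of Hamiltonian diffeomorphisms of $\R^{2n}$, or of a product of at least three closed surfaces of positive genus, is not quasi-isometric to any normed space for Hofer's metric. The obstruction is an explicit family of short commutators whose members cannot be joined to the identity by short paths in a coherent way.
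\end{abstract}

\section{Introduction}

Our aim is to show that the flats found in groups of \textit{Hamiltonian diffeomorphisms} do not describe their large-scale geometry. For certain symplectic manifolds, the group, equipped with \textit{Hofer's distance}, is quasi-isometric to no normed vector space. We first fix the notation.

Let $(M,\omega)$ be a connected symplectic manifold. A compactly supported function $H:M\times[0,1]\to\R$ generates an isotopy through the equation $\iota_{X_{H_t}}\omega=-dH_t$. Its length is $\int_0^1\osc(H_t)\,dt$, where $\osc=\max-\min$. The endpoints of these isotopies form a group $\G$. We write $\|g\|$ for the infimum of the lengths of the isotopies ending at $g$. The formula $\rho(g,g')=\|g'g^{-1}\|$ defines a bi-invariant distance \cite{Ho,LM}. The closed ball of radius $r$ about the identity is denoted by $B(r)$.

Much of what is known about $(\G,\rho)$ expresses some kind of flatness. For $M=\R^{2n}$, Bialy and Polterovich \cite{BP} found a $C^1$-neighbourhood of the identity that is isometric to a piece of a normed space. At large scale, Py \cite{Py} constructed quasi-flats of every dimension when $M$ contains an incompressible Lagrangian of nonpositive curvature, and Usher \cite{Us} obtained infinite-dimensional ones for a wide class of manifolds. Kapovich and Polterovich had asked whether $\G$ is quasi-isometric to a line when $M$ is the sphere \cite[Problem 21]{MS}. This too was settled by producing large flats \cite{CGHS,PS23}.

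It is then natural to ask whether $\G$ is itself quasi-isometric to a normed space of infinite dimension. The group law is known to be far from commutative at large scale \cite{Kh,AGK,PS26}, and random walks hint at non-flat behaviour \cite{Da}. But a quasi-isometry need not respect the group law. Moreover, embedding a metric space into $\G$ cannot distinguish $\G$ from $C([0,1])$, which contains every separable metric space. We use instead an obstruction to \textit{extending} maps.

Let $Z\subset B(r)$. A \textit{$(C,\eta)$-contraction} of $Z$ is a map $\sigma:Z\times[0,1]\to\G$ such that $\sigma(g,0)=1$, $\sigma(g,1)=g$ and
\begin{equation}\label{contr}
\rho\bigl(\sigma(g,s),\sigma(g',s')\bigr)\le C\rho(g,g')+Cr|s-s'|+\eta r .
\end{equation}
No continuity is required, and the image may leave $B(r)$.

\begin{main}
Suppose that $M$ is one of the following:

\noindent$\bullet$ the standard $\R^{2n}$, with $n\ge1$;

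\noindent$\bullet$ a product of $n\ge3$ closed surfaces of positive genus, each with an area form, for instance the standard torus $\T^{2n}$.

\noindent Then for every $C\ge1$ there exist $\eta>0$ and an integer $N$ with the following property. For every $r\ge800$, the ball $B(r)$ contains a set of at most $N$ elements which has no $(C,\eta)$-contraction.
\end{main}

\begin{cor}
Let $M$ be as above. Let $Y$ be a convex subset of a normed space, a {\rm CAT(0)} space, or more generally a space with a conical geodesic bicombing \cite{DL}. Then:

\noindent$\bullet$ $\G$ is not quasi-isometric to $Y$, nor even a coarse Lipschitz retract of $Y$;

\noindent$\bullet$ no asymptotic cone of $\G$ is bi-Lipschitz homeomorphic to $Y$;

\noindent$\bullet$ if $M=\R^{2n}$, no nonempty open subset of $(\G,\rho)$ is bi-Lipschitz homeomorphic to $Y$.
\end{cor}

\noindent\textit{Proof}: the geodesics issued from a point $y_0\in Y$ give a contraction $\sigma_Y$ satisfying
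$$d(\sigma_Y(y,s),\sigma_Y(y',s'))\le d(y,y')+|s-s'|\,d(y_0,y).$$
Transported to a coarse retract, it yields (\ref{contr}) on every ball, with a fixed $C$ and a fixed additive constant in place of $\eta r$. For large $r$ this contradicts the theorem.

In the second case, the unit ball of the cone has a $(C,0)$-contraction for some $C$. Take the corresponding $\eta$ and $N$, the sets $Z_i\subset B(r_i)$ at the scales defining the cone, and an integer $m\ge2C/\eta$. Choose representing sequences for the finitely many points $\sigma(g,j/m)$, where $g$ is in the limit of the $Z_i$. For almost every $i$, they satisfy (\ref{contr}) with error $\eta r_i/2$. Rounding $s$ down to a multiple of $1/m$ then gives a $(C,\eta)$-contraction of $Z_i$, which is impossible.

In the third case, after a translation, some small ball $B(r)$ has a $(C,0)$-contraction. Conjugation by a dilation multiplies $\rho$ by a constant, so every ball has one. \hfill$\Box$

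\medskip
\noindent{\bf Remarks.}

\noindent$\bullet$ For the closed manifolds of the theorem, \cite{Us} and Aharoni's theorem \cite{Ah} show that every separable metric space embeds quasi-isometrically in $\G$. Thus $\G$ and $C([0,1])$ embed quasi-isometrically in each other without being quasi-isometric. The last assertion of the corollary shows that the local flatness of \cite{BP} fails on Hofer neighbourhoods, even up to a bi-Lipschitz change of distance.

\noindent$\bullet$ Here is the idea. We line up $k+2$ flows $x_0,\dots,x_{k+1}$ so that only consecutive ones interact. Conjugating $x_0$ by $x_k(t_k)\cdots x_1(t_1)$ carries its support into that of $x_{k+1}$. The resulting commutator is trivial as soon as one link is missing, so its norm is $O(\min t_i)$. On the set $\{\min t_i=\delta\}$ there are thus $k$ different reasons for the norm to be $O(\delta)$. We show that reconciling them costs an amount of order $k\delta$.

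\noindent$\bullet$ Several ingredients are borrowed. The commutator estimate is in the spirit of \cite{EP}, and lifting to a covering comes from \cite{LP,Py}. Composing strong shears to create long bars recalls the egg-beater maps of \cite{PS16}. We use the generating functions of \cite{Ch,Si} and the sheaf quantization of \cite{GKS,GS,AI}. The role of coherence in extension problems for persistence modules was pointed out in \cite{BSN}.

\noindent$\bullet$ We do not treat closed manifolds of dimension $2$ or $4$, and in particular the sphere. Also, the dimension of our families grows with $C$, so we obtain nothing about isoperimetric inequalities in a fixed dimension.

\medskip
Section 2 bounds the persistent homology of a family of generating functions by the length of a coarse homotopy. The theorem is deduced from this bound in Section 3.

\section{An inequality between persistence and length}

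Homology and sheaves have coefficients in $\F=\Z/2\Z$, so that no signs occur. Let $\T=\R^n/\Lambda\Z^n$ be a torus, and write $(q,p)$ for the coordinates on $T^*\T$, with $\omega=dp\wedge dq$. Let $\Lag$ be the orbit of the zero section $L_0$ under compactly supported Hamiltonian isotopies. For $L,L'\in\Lag$, let $\rho(L,L')$ be the infimum of the lengths of those taking $L$ to $L'$.

A \textit{generating function} of $L\in\Lag$ is a smooth function $S(q,e)$ on $\T\times\R^d$ with three properties. First, for some nondegenerate quadratic form $Q(e)$, the difference $S-Q$ and its first derivatives are bounded. Second, $0$ is a regular value of $\partial_eS$. Third, $(q,e)\mapsto(q,\partial_qS)$ is a diffeomorphism from $\{\partial_eS=0\}$ onto $L$. Every $L\in\Lag$ has a generating function \cite{Si}.

\begin{proposition}\label{ineq}
For each $k$ there is a constant $c_k>0$ with the following property. Let $K$ be a contractible finite cubical complex of dimension at most $k$. Let $(S_t)_{t\in K}$ be a continuous family of generating functions with the same quadratic form. Fix $p^*\in\R^n$, and define on $K\times\R^n\times\R^d$ the function
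$$f(t,q,e)=S_t(q,e)-p^*\cdot q.$$
Suppose given $\eps>0$ and Lagrangians $L_{v,j}\in\Lag$, indexed by the vertices $v$ of $K$ and the integers $0\le j\le\ell$, such that:

\noindent{\rm(i)} $|S_t-S_{t'}|\le\eps$ when $t$ and $t'$ lie in the same closed cell;

\noindent{\rm(ii)} $\rho(L_{v,j},L_{v',j'})<\eps$ when $v,v'$ lie in the same closed cell and $|j-j'|\le1$;

\noindent{\rm(iii)} $S_v$ generates $L_{v,0}$, and $L_{v,\ell}$ is disjoint from the section $\{p=p^*\}$.

\noindent Then for every $a$, the inclusion $\{f<a\}\subset\{f<a+(4\ell+c_k)\eps\}$ is zero in reduced homology.
\end{proposition}

The essential point is that the coefficient of $\ell\eps$ does not depend on $k$. The $L_{v,j}$ need not come from a continuous family. We shall interpolate between them algebraically, using sheaves.

Write $(s;\zeta)$ for the coordinates on $T^*\R$. Let $\mathscr D$ be the bounded derived category of sheaves on $\T\times\R$ with microsupport in $\{\zeta\ge0\}$. It carries translation functors $T_a$ in the variable $s$, and natural morphisms $\tau_a:F\to T_aF$ for $a\ge0$. Two objects $F,F'$ are \textit{$b$-interleaved} if $\tau_{2b}:F\to T_{2b}F$ factors through $T_bF'$, and $\tau_{2b}:F'\to T_{2b}F'$ factors through $T_bF$. We use two known results.

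\noindent$\bullet$ A compactly supported Hamiltonian $H$ on $T^*\T$ defines an autoequivalence $\Psi_H$ of $\mathscr D$. It commutes with $T_a$ and $\tau_a$, and is compatible with concatenation of isotopies. Outside the zero section, it moves microsupports by the homogeneous lift of the isotopy \cite{GKS,GS}. Here the covector $(q,s;-\zeta p,\zeta)$ lies over $(q,p)$.

\noindent$\bullet$ If $b$ exceeds the length of the isotopy, then $F$ and $\Psi_HF$ are $b$-interleaved \cite[\S4]{AI}.

Let $\pi:\T\times\R^d\times\R\to\T\times\R$ be the projection. To a generating function $S$ we attach the object
$$F_S=R\pi_*\bigl(\F_{\{S(q,e)>s\}}\bigr)[\mathrm{ind}\,Q].$$
By the estimate for non-proper direct images \cite[Theorem 1.16]{GS}, each point of its microsupport off the zero section is a limit of covectors $(q,S;-\zeta\partial_qS,\zeta)$ with $\zeta>0$ and $\zeta\partial_eS\to0$. Now $\partial_qS$ is bounded and $\partial_eS$ is proper. Hence these points lie in the cone
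$$\{(q,S(q,e);-\zeta\,\partial_qS,\zeta):\ \partial_eS=0,\ \zeta>0\},$$
which is a connected conic Lagrangian lifting $L$.

We have $F_Q\simeq F_0=\F_{\{s<0\}}$. An inequality $S\le S'$ between functions with the same quadratic form gives a morphism $F_S\to F_{S'}$. It equals $\tau_a$ when $S'=S+a$. Comparing $S$ with $Q\pm\mathrm{const}$, we see that $F_S$ vanishes for $s\gg0$ and is the constant sheaf $\F$ for $s\ll0$. Restriction to $s\ll0$ thus gives maps
$$\Hom(F_S,T_aF_{S'}[i])\to H^i(\T),$$
compatible with composition. We call the image of a morphism its \textit{value at infinity}. Put
$$\nu(S)=\inf\{a:\ \text{some morphism }F_S\to T_aF_0\text{ has value $1$ at infinity}\}.$$
This number is finite and satisfies $\nu(S+a)=\nu(S)+a$. If $S$ and $S'$ have the same quadratic form, then $|\nu(S)-\nu(S')|\le\sup|S-S'|$.

\begin{lemma}\label{acyc}
Let $S,S'$ generate $L,L'$, with $\rho(L,L')<\eps$. Let $\theta\ge2\eps+|\nu(S)-\nu(S')|$.

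\noindent{\rm(a)} Some morphism $F_S\to T_\theta F_{S'}$ has value $1$ at infinity.

\noindent{\rm(b)} If $a\ge0$ and $u:F_S\to T_aF_{S'}[i]$ has value $0$ at infinity, then $\tau_{2\theta}u=0$. This applies to every $u$ when $i<0$.
\end{lemma}

\noindent\textit{Proof}: let $H$ take $L_0$ to $L$. The microsupport of $\Psi_H^{-1}F_S$ lies in the union of the zero section and the positive conormal of some $\T\times\{c\}$. Being interleaved with $F_S$, this object is $0$ for $s\gg0$ and $\F$ for $s\ll0$. It is therefore $T_cF_0$, and $F_S\simeq T_c\Psi_HF_0$.

It follows that $\Hom(F_S,T_aF_S[i])\simeq H^i(\T)$ for $a\ge0$. On this space the value at infinity is surjective, since $H^*(\T)$ acts on every sheaf. It is therefore also injective.

Now let $H'$ take $L$ to $L'$ with length less than $\eps$. The first paragraph, applied to the concatenation of $H$ and $H'$, gives $F_{S'+c'}\simeq\Psi_{H'}F_S$ for some constant $c'$. So $F_S$ and $F_{S'+c'}$ are $\eps$-interleaved. The morphisms involved have value $1$ at infinity, because their composites do. Hence $|\nu(S')+c'-\nu(S)|\le\eps$, so that $F_S$ and $F_{S'}$ are $\theta$-interleaved. This gives (a).

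For (b), factor $\tau_{2\theta}$ on $F_{S'}$ as $\alpha\beta$, with $\beta:F_{S'}\to T_\theta F_S$. The morphism $\beta u:F_S\to T_{a+\theta}F_S[i]$ has value $0$ at infinity, so it vanishes. Thus $\tau_{2\theta}u=\alpha\beta u=0$. \hfill$\Box$

\medskip
\noindent\textit{Proof of the proposition}: write $|c|$ for the dimension of a cell $c$, and $c'<c$ when $c'$ is a proper face of $c$. Choose a vertex $v(c)$ of each cell and set $S_{c,0}=S_{v(c)}+|c|\eps$. By (i), we have $S_{c',0}\le S_{c,0}\le S_{c',0}+(k+1)\eps$ for $c'<c$. For $j\ge1$, choose a generating function $S_{c,j}$ of $L_{v(c),j}$, and add a constant to it so that $\nu(S_{c,j})=\nu(S_{c,0})$.

Put $\theta=(k+3)\eps$. Lemma \ref{acyc} applies with this $\theta$ to $S_{c',j'}$ and $S_{c,j}$ whenever $c'\le c$ and $|j-j'|\le1$. When $c=c'$, part (a) even holds with $2\eps$ in place of $\theta$.

We need to work with complexes. Give $\T\times\R$ the coarser topology whose open sets are the usual open sets that are stable under decreasing $s$. Direct image to this topology is fully faithful on $\mathscr D$ \cite[\S\S3.5, 5.2]{KS}. There, $\tau_a$ is a natural transformation of ordinary sheaves, given by restriction of sections. Let $I_{c,j}$ be the direct image of the Godement resolution of $\F_{\{S_{c,j}>s\}}$, shifted by the index. It is a bounded below complex of injective sheaves representing $F_{S_{c,j}}$.

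An element of the complex $\Hom^\bullet(I,T_aI')$ is said to have \textit{level} $a$, and we write $\partial$ for the differential. Levels add under composition. They can be raised by means of $\tau$, which commutes strictly with everything. In each of the three equations below, $m=|c|-|c'|$, and the right side is raised by $2\theta$ to the level of the left side.

\textit{Differentials.} Fix $j$. For $c'<c$ we construct $D_{cc'}:I_{c',j}\to I_{c,j}$, of degree $1-m$ and level $(3m-2)\theta$, such that
$$\partial D_{cc'}=\sum_{c'<c''<c}D_{cc''}D_{c''c'}.$$
For $m=1$ take a cocycle with value $1$ at infinity. For $m\ge2$ we proceed by induction. The equations already solved show that the right side is a cocycle, of degree $2-m$ and level $(3m-4)\theta$. Its value at infinity is zero: for $m=2$ because there are exactly two terms, each with value $1$, and for $m>2$ because the degree is negative. Lemma \ref{acyc}(b) then provides $D_{cc'}$.

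For $j=0$ we make a specific choice. We take the maps induced by $S_{c',0}\le S_{c,0}$ when $m=1$, and zero when $m\ge2$. The equation holds because the Godement resolution is functorial.

\textit{Maps.} For $c'\le c$ we construct $\alpha_{cc'}:I_{c',j}\to I_{c,j+1}$, of degree $-m$ and level $2\eps+3m\theta$, such that
$$\partial\alpha_{cc'}=(D\alpha+\alpha D)_{cc'}.$$
Products are matrix products. For $m=0$ take a cocycle with value $1$ at infinity. For $m\ge1$ the right side involves only components already constructed, and it is a cocycle of degree $1-m$. For $m=1$ it has two terms, each with value $1$. So Lemma \ref{acyc}(b) applies again. In the same way we obtain $\beta_{cc'}:I_{c',j+1}\to I_{c,j}$.

\textit{Homotopies.} For $c'\le c$ we construct $h_{cc'}:I_{c',j}\to I_{c,j}$, of degree $-1-m$ and level $4\eps+2\theta+3m\theta$, such that
$$\partial h_{cc'}=(\beta\alpha+\tau_{4\eps}+Dh+hD)_{cc'}.$$
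Here $\tau_{4\eps}$ is a diagonal matrix. By induction the right side is a cocycle of degree $-m$, and for $m=0$ its value at infinity is $1+1=0$. The lemma applies once more.

Now form
$$X_j=\bigoplus_cT_{3\theta|c|}I_{c,j}[-|c|],$$
and add $\tau_{2\theta}D$ to its differential. The first equation says that $X_j$ is a complex. The second says that $\alpha:X_j\to T_{2\eps}X_{j+1}$ and $\beta:X_{j+1}\to T_{2\eps}X_j$ are chain maps. The third says that $\tau_{2\theta}\beta\alpha$ is homotopic to $\tau_{2\theta+4\eps}$.

Compose the $\ell$ maps $\alpha$, then the $\ell$ maps $\beta$, then $\tau_{2\theta}$. We can cancel the pairs $\beta\alpha$ one after the other, starting from the middle. The single factor $\tau_{2\theta}$ serves for all of them, since it commutes with every map and survives each cancellation. We conclude that, for $\Delta=4\ell\eps+2\theta$,
\begin{equation}\label{factor}
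\tau_\Delta:X_0\to T_\Delta X_0\quad\text{factors up to homotopy through a translate of }X_\ell .
\end{equation}

Pull everything back to $\R^n\times\R$, and take sections over the open set $\Omega_a=\{s<a+p^*\cdot q\}$. For one generating function $S$, these sections compute, up to a shift in degree,
$$H^*\bigl(\R^n\times\R^d,\ \{S-p^*\cdot q<a\}\bigr),$$
and $\tau$ induces the restriction maps.

For $S=S_{c,\ell}$ this group is zero. Indeed, $S-p^*\cdot q$ has no critical point, by (iii). Its gradient is periodic in $q$ and large when $e$ is large, so it is bounded away from $0$. The normalized gradient flow then shows that each sublevel set is homotopy equivalent to the whole space. Since $D$ is triangular, the sections of $X_\ell$ over every $\Omega_a$ form an acyclic complex.

The sections of $X_0$ form the cellular cochain complex of $K$ with coefficients in the strict diagram of these relative cochain complexes. Filtering $K$ by its skeleta, one sees that it computes $H^*(K\times\R^n\times\R^d,W_a)$, naturally in $a$, where
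$$W_a=\bigcup_c\ \overline c\times\{S_{c,0}+3\theta|c|-p^*\cdot q<a\}.$$
The ambient space is contractible. So (\ref{factor}) shows that $W_a\subset W_{a+\Delta}$ is zero in reduced cohomology, and hence in reduced homology. Finally, (i) gives
$$\{f<a\}\subset W_{a+(k+1)\eps+3k\theta}\qquad\text{and}\qquad W_a\subset\{f<a+\eps\}.$$
The proposition follows, with $c_k=k+2+(3k+2)(k+3)$. \hfill$\Box$

\section{Proof of the theorem}

Fix $C\ge1$ and $r\ge800$. Put
$$\kappa=200,\qquad k=\max(n,\lceil140\kappa C\rceil),\qquad\delta=\frac r{4\kappa}\ge1,\qquad\eta=\frac1{16+4c_k}.$$
Our parameter space is
$$K=\{t\in[\delta,k\delta]^k:\ \min_it_i=\delta\}.$$
It is a union of faces of a cube, star-shaped about $(\delta,\dots,\delta)$. For $t\in K$ we also set $t_0=t_{k+1}=k\delta$.

We begin with some classical facts on generating functions of maps \cite{Ch,Si,MS}. A function $G$, bounded together with its first derivatives, \textit{generates} the map $\psi:(q,p)\mapsto(q',p')$ if the graph of $\psi$ is given by
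$$q'-q=\partial_pG(q',p),\qquad p'-p=-\partial_qG(q',p).$$
Such a $\psi$ will be called a \textit{step}. Along a path $G_s$, the corresponding isotopy has the Hamiltonian $(q',p')\mapsto\partial_sG_s(q',p)$. We shall meet three kinds of steps.

\noindent$\bullet$ If $G$ depends only on one coordinate $q_a$ and on the $p_b$ with $b\ne a$, it generates the time-one map of its own flow.

\noindent$\bullet$ If $G$ has compact support and $\|\partial_q\partial_pG\|<1$, it generates a Hamiltonian diffeomorphism supported in $\mathrm{supp}\,G$. For two such functions, the distance between the two maps is at most $\osc(G-G')$.

\noindent$\bullet$ If $H\ge0$ has compact support, its flow at a small time $s\ge0$ is generated by a function $G_s\ge0$. This function vanishes on every open set where $H$ does, and $|G_s-G_{s'}|\le|s-s'|\max H$.

If $G_1,\dots,G_m$ generate $\psi_1,\dots,\psi_m$, then $\psi_m\cdots\psi_1(L_0)$ has the generating function
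\begin{equation}\label{broken}
S=\sum_{j=2}^mp_j\cdot(q_j-q_{j-1})-\sum_{j=1}^mG_j(q_j,p_j),\qquad p_1=0 .
\end{equation}
Here $q_j,p_j$ are vectors. The base variable is $q=q_m$, and the fibre variables are the $p_j$ and the $q_j-q_{j-1}$, for $j\ge2$.

\medskip
In each of the two cases of the theorem, we now associate a Lagrangian $L(g)\in\Lag$ to elements $g\in\G$. We also construct a vector $p^*\ne0$ and paths $x_i:[0,k\delta]\to\G$, for $0\le i\le k+1$, with the following properties.

\noindent(P1) $x_i(0)=1$ and $\rho(x_i(s),x_i(s'))\le\kappa|s-s'|$.

\noindent(P2) $x_i(s)$ and $x_j(s')$ commute if $|i-j|\ge2$.

\noindent(P3) Acting on $T^*\T$, the map $x_i(s)$ fixes $L_0$ pointwise if $i\ge1$, and fixes $\{p=p^*\}$ pointwise if $i\le k$.

\noindent(P4) For $t\in K$, the Lagrangian $L(x_{k+1}(t_{k+1})\cdots x_0(t_0))$ has a generating function $S_t$ of the form (\ref{broken}), with $m$ independent of $t$. The $G_j$ are nonnegative and vanish on $\{q=0\}$, and $|S_t-S_{t'}|\le\kappa\sum_i|t_i-t_i'|$.

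\medskip
\textit{Euclidean space.} Put $m=8(k+2)$. Choose a smooth function $\phi:\R^n\to[0,2]$, supported in $\{|\xi|\le3\}$, such that
$$\phi(0)=0,\qquad|\nabla\phi|\le3,\qquad\phi(\xi)\ge2|\xi|-\frac1{mk\delta}\ \text{ for }|\xi|\le1 .$$
Choose also $\chi:\R^n\to[0,1]$, supported in $\{|p|<4\}$, with $\chi(0)=1$ and $|\nabla\chi|\le0.3$. Let $(\mathbf e_a)$ be the standard basis of $\R^n$. Set $\bar p_j=(j-1)\mathbf e_1$ and $p^*=\bar p_{m+1}$. For $1\le j\le m$ define
$$G_j^s(q,p)=s\,\phi(q/s)\,\chi(p-\bar p_j),\qquad G_j^0=0 .$$
Since $\|\partial_q\partial_pG_j^s\|\le0.9$, this function generates a step $\psi_j^s$ of the second kind. We take
$$x_i(s)=\psi^s_{8i+8}\cdots\psi^s_{8i+1}.$$
We have $|\partial_sG_j^s|\le2+3\cdot3=11$, which gives (P1) and the estimate in (P4). Properties (P2) and (P3) follow from the position of the supports in the variable $p$.

The argument below involves only finitely many further elements of $\G$ and finitely many isotopies. Once these are chosen, we take $\Lambda$ so large that they, and the $G_j^s$, are supported where $|q|<\Lambda/2$. They then act on $T^*\T$, and we put $L(g)=g(L_0)$. Property (P4) is formula (\ref{broken}).

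\medskip
\textit{Products of surfaces.} In each factor $\Sigma_a$, choose two simple closed curves that meet transversally at a single point. A neighbourhood of their union is symplectomorphic to $\{|p_a|<b\}\cup\{|q_a|<b\}\subset\R^2/\Z^2$, for some $b<1/4$. Call the two annuli $A_a=\{|p_a|<b\}$ and $B_a=\{|q_a|<b\}$.

The covering of $\Sigma_a$ associated with $\pi_1(A_a)$ is a cylinder. It contains a copy of $A_a$, crossed by a strip that covers $B_a$ and joins the two ends. The union of this copy and this strip is identified with $\{|p_a|<b\}\cup\{|q_a|<b\}\subset T^*(\R/\Z)$. In both cylinders, the complement consists of two half-planes of infinite area. After decreasing $b$ slightly, Moser's argument extends the identification to a symplectomorphism of the cylinders. We thus obtain a symplectic covering $T^*\T\to M$, with $\Lambda=1$.

Lifting a Hamiltonian isotopy that ends at $g$ gives a lift $\widetilde g$. It does not depend on the isotopy, because Hamiltonian loops on $M$ have contractible orbits (see \cite[\S2]{Py}). So $\G$ acts on $T^*\T$, and we put $L(g)=\widetilde g(L_0)$. A lifted Hamiltonian, normalized to take the value $0$, can be cut off far away without increasing its oscillation. Hence $L(g)\in\Lag$ and $\rho(L(g),L(g'))\le\rho(g,g')$.

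Let $a(i)\in\{1,\dots,n\}$ be congruent to $i+1$ modulo $n$, and put $\mu=b/(2k+4)$. Define a staircase by
$$P_0=0,\qquad P_{i+1}=P_i+\mu\,\mathbf e_{a(i)},\qquad p^*=P_{k+2}.$$
Let $\vartheta:(-b,b)\to[0,1]$ be smooth with compact support, zero near $0$, and equal to $1$ at $\pm b/2$. Let $\chi:\R^{n-1}\to[0,1]$ be equal to $1$ on the ball of radius $\mu/8$, and supported in the ball of radius $\mu/4$. Write $\pi_i:\R^n\to\R^{n-1}$ for the projection that forgets the coordinate $a(i)$. On $B_{a(i)}\times\prod_{a\ne a(i)}A_a$, set
\begin{equation}\label{gate}
H_i=\vartheta(q_{a(i)})\,\chi(\pi_i(p-P_i)),
\end{equation}
and extend $H_i$ by zero to $M$. Let $x_i(s)$ be its flow. Property (P1) is clear.

For (P2), let $j\ge i+2$. We claim that one of the indices $a(i+1),\dots,a(j-1)$ differs from both $a(i)$ and $a(j)$. If $a(j)\ne a(i+1)$, take $a(i+1)$. Otherwise $j\ge i+1+n$, and we take $a(i+2)$; this is where we use $n\ge3$. In that coordinate $P_i$ and $P_j$ differ by at least $\mu$, so $H_i$ and $H_j$ have disjoint supports. Similarly, the coordinate $a(i-1)$ separates the support of $H_i$ from $\{p=0\}$ when $i\ge1$. The coordinate $a(i+1)$ separates it from $\{p=p^*\}$ when $i\le k$. This proves (P3).

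The lift of $H_i$ to $T^*\T$ is a sum $H_i^0+H_i^1$ of two functions with disjoint supports and values in $[0,1]$. The first is given by formula (\ref{gate}), and the second collects the other sheets. Both vanish near the fibre $\{q=0\}$, since $H_i$ vanishes near its image in $M$. Cut off $H_i^1$ outside a compact set containing the tracks of $L_0$ under the isotopies in (P4), for all $t\in K$.

On these tracks, the lift of $x_i(t_i)$ is then a composition of steps. It begins with the \textit{principal} step, generated by $t_iH_i^0$, which is of the first kind. This is followed by a fixed large number of \textit{auxiliary} steps of the third kind, which cut the flow of $H_i^1$ into equal parts. Formula (\ref{broken}) gives (P4), with $|S_t-S_{t'}|\le2\sum_i|t_i-t'_i|$.

\medskip
We now treat the two cases together. For $t\in K$, put
$$z=x_0(k\delta),\qquad y=x_{k+1}(k\delta),\qquad w(t)=x_k(t_k)\cdots x_1(t_1),$$
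$$u(t)=w(t)\,z\,w(t)^{-1},\qquad\Phi(t)=y^{-1}u(t)^{-1}y\,u(t).$$

We claim that $\Phi(t)\in B(r)$. Choose $i$ with $t_i=\delta$, and delete the factor $x_i(t_i)$ from $w(t)$. What remains is a product $w_+w_-$, where $w_+$ contains the factors of index greater than $i$ and $w_-$ the others. By (P2), $w_+$ commutes with $w_-$ and $z$. So $u(t)$ becomes $w_-zw_-^{-1}$, which commutes with $y$, and $\Phi(t)$ becomes the identity. The deleted factor occurred four times in $\Phi(t)$. By bi-invariance and (P1), we get $\|\Phi(t)\|\le4\kappa\delta=r$.

Cut $[\delta,k\delta]$ into $\lceil2Ck^2/\eta\rceil$ equal intervals, and give $K$ the resulting cubical structure. Let $Z$ be the set of the $\Phi(v)$, where $v$ is a vertex. Its cardinality is bounded in terms of $C$ and $n$ only. If $t$ and $t'$ lie in the same cell, then $\kappa\sum_i|t_i-t_i'|\le\eta r/(8C)$, and hence
$$\rho(u(t),u(t'))\le\frac{\eta r}{4},\qquad\rho(\Phi(t),\Phi(t'))\le\frac{\eta r}{2C},\qquad|S_t-S_{t'}|\le\frac{\eta r}8 .$$

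Suppose that $Z$ has a $(C,\eta)$-contraction $\sigma$. Put $\ell=\lceil C/\eta\rceil$ and $\eps=4\eta r$, and define
$$g_{v,j}=u(v)\,y\,\sigma\bigl(\Phi(v),1-j/\ell\bigr),\qquad0\le j\le\ell .$$
If $v,v'$ lie in the same cell and $|j-j'|\le1$, then bi-invariance and (\ref{contr}) give
$$\rho(g_{v,j},g_{v',j'})\le\frac{\eta r}4+\frac{\eta r}2+\frac{Cr}\ell+\eta r<\eps .$$
The Lagrangians $L_{v,j}=L(g_{v,j})$ therefore satisfy hypothesis (ii) of Proposition \ref{ineq}. (In the Euclidean case, $\Lambda$ is fixed at this point. It must be large enough for isotopies reaching the $g_{v,j}$ and for isotopies realizing these strict inequalities.) Hypothesis (i) has been checked above.

We have $g_{v,0}=y\,u(v)$ and $g_{v,\ell}=u(v)\,y$. By (P3), both $w(v)$ and $y$ fix $L_0$, so that
$$L_{v,0}=L(y\,w(v)\,z),\qquad L_{v,\ell}=L(w(v)\,z).$$
The first is generated by $S_v$. The second is disjoint from $\{p=p^*\}$, because $w(v)z$ fixes this section and $L_0$ does not meet it. So (iii) holds too.

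Let $f=S_t-p^*\cdot q$. Our choice of constants gives
$$(4\ell+c_k)\eps\le16Cr+(16+4c_k)\eta r\le17Cr=68\kappa C\delta\le\frac{k\delta}2-2 .$$
By Proposition \ref{ineq}, the inclusion $\{f<2-k\delta/2\}\subset\{f<0\}$ is zero in reduced homology. The next proposition says that it is not, and this contradiction completes the proof of the theorem.

\begin{proposition}
The set $\{f\le1-k\delta/2\}$ carries a sphere whose reduced homology class in $\{f<0\}$ is not zero.
\end{proposition}

\noindent\textit{Proof}: we use the coordinates $(t,q_1,\dots,q_m,p_2,\dots,p_m)$ of (\ref{broken}), with $q_j\in\R^n$. By (P4), $f$ vanishes where $q_1=\dots=q_m=0$. The projection $(q_1,\dots,q_m)$ therefore maps $\{f<0\}$ into $\R^{nm}\setminus\{0\}$. It suffices to find a sphere in $\{f\le1-k\delta/2\}$ whose projection has degree one around the origin.

The parameter $t$ will vary along this sphere, according to the following rule. For $U=(U_0,\dots,U_{k+1})\in[0,1]^{k+2}$, define $t(U)\in K$ by
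$$t_i(U)=\delta+(k-1)\delta\,\bigl(U_i-\min(U_1,\dots,U_k)\bigr),\qquad1\le i\le k .$$
We claim that
\begin{equation}\label{gain}
\sum_{i=0}^{k+1}t_i(U)\,U_i\ge\frac{k\delta}2\qquad\text{whenever }\max_iU_i=1 .
\end{equation}
This is clear if $U_0=1$ or $U_{k+1}=1$. Otherwise $U_i=1$ for some $1\le i\le k$. If $\min(U_1,\dots,U_k)\ge1/2$, each of the $k$ middle terms is at least $\delta/2$. If not, then $t_i(U)\ge k\delta/2$. This proves (\ref{gain}).

We also use summation by parts. If $\bar p_1=0$ and $\bar p_{m+1}=p^*$, then
\begin{equation}\label{parts}
\sum_{j=2}^m\bar p_j\cdot(q_j-q_{j-1})-p^*\cdot q_m=-\sum_{j=1}^m(\bar p_{j+1}-\bar p_j)\cdot q_j .
\end{equation}

\textit{Euclidean space.} Let $(\xi_1,\dots,\xi_m)$ range over the boundary of the product of $m$ unit balls of $\R^n$. Let $U_i$ be the largest of the $|\xi_j|$ with $8i<j\le8i+8$, so that $\max_iU_i=1$. Take $t=t(U)$, $p_j=\bar p_j$, and $q_j=t_i\xi_j$ for $8i<j\le8i+8$. By (\ref{parts}), the contribution of the index $j$ to $f$ is at most
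$$t_i|\xi_j|-t_i\,\phi(\xi_j)\le-t_i|\xi_j|+\frac1m .$$
Hence $f\le1-\sum_it_iU_i\le1-k\delta/2$. The $q_j$ are positive multiples of the $\xi_j$, so the projection has degree one.

\textit{Products of surfaces.} Let $j(i)$ be the index of the principal step of $x_i$; in particular $j(0)=1$. Put $\bar p_{j(i)}=P_i$, and $\bar p_j=P_{i+1}$ for the auxiliary steps of $x_i$. Put also $\bar p_{m+1}=p^*$. Let $\xi_i$ be the coordinate of index $a(i)$ of the vector $q_{j(i)}$. The right side of (\ref{parts}) is then $-\mu\sum_i\xi_i$.

Set $R=8k\delta/\mu$ and consider
$$\mathscr Q=\{(q_1,\dots,q_m):\ |\xi_i|\le b/2\text{ for all }i,\ \ |q_j-q_{j-1}|\le R\text{ for }j\ge2\}.$$
This set is convex and contains the origin in its interior. It is compact, since the $a(i)$ take all values from $1$ to $n$. For a point of the sphere $\partial\mathscr Q$, take
$$U_i=\vartheta(\xi_i),\qquad t=t(U),\qquad p_j=\bar p_j-\frac\mu{8R}(q_j-q_{j-1})\quad(j\ge2).$$
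Since $|p_j-\bar p_j|\le\mu/8$, the function generating the principal step of $x_i$ takes the value $t_iU_i$. Those generating the auxiliary steps are nonnegative. Also, $\mu\sum_i|\xi_i|\le b^2/4\le1$. Therefore
$$f\le1-\frac\mu{8R}\sum_{j=2}^m|q_j-q_{j-1}|^2-\sum_{i=0}^{k+1}t_iU_i .$$
On $\partial\mathscr Q$ there are two possibilities. If $|q_j-q_{j-1}|=R$ for some $j$, then $f\le1-k\delta$. If $|\xi_i|=b/2$ for some $i$, then $U_i=1$, and (\ref{gain}) gives $f\le1-k\delta/2$. The projection of this sphere is $\partial\mathscr Q$ itself, which has degree one around the origin. \hfill$\Box$

\end{document}
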